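# Finite Cohen–Macaulay type in dimension three and in even dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complete Cohen–Macaulay local $\mathbb C$-algebras of finite Cohen–Macaulay type in dimension three and in every even dimension $\ge 4$. Besides regular rings and simple hypersurface singularities, only the two three-dimensional rings found by Auslander and Reiten occur. We also classify the $\mathbb Q$-Gorenstein rings of finite type in all dimensions $\ge 3$, and prove that every ring of finite type of dimension $\ge2$ has rational singularities. No grading is assumed.

## 1. Introduction

Let $(R,\mathfrak m)$ be a complete Cohen–Macaulay local $\mathbb C$-algebra with residue field $\mathbb C$, dimension $d$ and canonical module $\omega$. It has *finite CM type* if it has only finitely many indecomposable maximal Cohen–Macaulay (MCM) modules up to isomorphism.

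Enomoto [En] parametrized the orders of finite CM type in dimension $d\geq 2$ by certain algebras of global dimension $d$ equipped with an exact structure. His correspondence does not say which rings actually occur. For commutative rings this is a basic problem of the subject, open since the 1980s; see [Yo, Ch. 16] and [LW2, Ch. 16]. To our knowledge, the best previous results are the following.

* The classification is known for $d\le2$. For $d=2$ the rings of finite CM type are the quotient singularities (Herzog [He], Auslander [Au2], Esnault [Es]).
* A Gorenstein ring has finite CM type if and only if it is regular or a simple (ADE) hypersurface singularity (Herzog [He], Knörrer [Kn], Buchweitz–Greuel–Schreyer [BGS]).
* Auslander and Reiten [AR] found two non-Gorenstein examples of dimension three:
$$
\mathsf V=\mathbb C[[x,y,z]]^{\{\pm1\}},\qquad
\mathsf W=\mathbb C[[x_0,x_1,x_2,y_0,y_1]]\Big/I_2\begin{pmatrix}x_0&x_1&y_0\\x_1&x_2&y_1\end{pmatrix}.
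$$
 They showed that for $d\ge3$ there are no other non-Gorenstein examples among quotient singularities and scrolls.
* Eisenbud and Herzog [EH] classified the standard graded rings of finite CM type. No further examples appear for $d\geq 3$.

There was no classification in any dimension $d\ge3$. We prove the following.

**Theorem A.** *Let $d\ge3$. Assume that $d=3$, or that $d$ is even, or that $R$ is $\mathbb Q$-Gorenstein. Then $R$ has finite CM type if and only if it is regular, a simple hypersurface singularity, or isomorphic to $\mathsf V$ or $\mathsf W$.*

Thus the Auslander–Reiten list is complete in dimension three, and finite CM type implies Gorenstein in dimensions $4,6,8,\dots$.

**Theorem B.** *Let $d\ge2$ and let $R$ have finite CM type. Then $R\to B$ splits as a map of $R$-modules for every big Cohen–Macaulay $R$-algebra $B$. In particular, $R$ has rational singularities.*

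We do not settle the case where $d\ge5$ is odd and the canonical class has infinite order. By Theorem A, any further example would have to be of this kind.

Theorem B is proved in §3. It implies that the canonical cover of a $\mathbb Q$-Gorenstein ring of finite CM type is Gorenstein, which leads to the classification of these rings (§4). In even dimensions, the Auslander–Reiten orbit of $\omega$ forces the canonical class to be torsion (§5). In dimension three, we show that a non-$\mathbb Q$-Gorenstein example is the base of a flipping contraction whose source again has singularities of finite CM type. By §4 these are terminal of index at most two, so the Kollár–Mori classification applies (§6).

## 2. Results used

Big Cohen–Macaulay modules are always *balanced*: every system of parameters is a regular sequence on them. In particular $\mathfrak mB\ne B$. We write $M^*$ for the dual of a module with respect to its ring.

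**Fact 1** ([Au1]; [Yo, Chs. 3–4]). A ring $R$ of finite CM type has an isolated singularity, so it is a normal domain if $d\ge2$. In that case the Auslander–Reiten translation is given by $\tau M=\operatorname{Hom}_R(N,\omega)$, where $N$ is the syzygy $\Omega^{d-2}(M^*)$ with free summands removed. It is a bijection from the indecomposable MCM modules other than $R$ to those other than $\omega$.

**Fact 2** ([He], [Kn], [BGS]). A Gorenstein ring $R$ of positive dimension has finite CM type if and only if it is regular or a simple hypersurface singularity.

**Fact 3** ([AR]). The rings $\mathsf V$ and $\mathsf W$ have finite CM type. Let $d\ge3$, and let $G\subset \mathrm{GL}_d(\mathbb C)$ be a nontrivial finite group without pseudo-reflections. If $\mathbb C[[x_1,\dots,x_d]]^G$ has finite CM type, then it is isomorphic to $\mathsf V$.

**Fact 4** ([HH]). Complete local domains containing $\mathbb Q$ have big Cohen–Macaulay algebras. For a surjection $T\to R$ of such domains, there are big Cohen–Macaulay algebras $B'$ over $T$ and $B$ over $R$ with a compatible map $B'\to B$.

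**Fact 5** ([Ho, Theorem A]). Every big Cohen–Macaulay $R$-module is a direct limit of finitely generated MCM modules.

**Fact 6** ([LW2, Ch. 2]; [LW1]). If $M$ is a finitely generated module over a noetherian local ring, only finitely many indecomposables occur as direct summands of the modules $M^n$. If an excellent Cohen–Macaulay local ring has finite CM type, so does its completion.

**Fact 7** ([Mo]; [KM1, §4]; see also the section "Index two germs" of [MP]). Let $Y\to (X,o)$ be a flipping contraction of complex threefolds, with possibly reducible central fibre. Suppose that $Y$ is terminal and $2K_Y$ is Cartier. Then $Y$ has exactly one non-Gorenstein point over $o$. There is a power series $p$ such that this point has index-one cover
$$\{x_1x_2+p(x_3^2,x_4)=0\}\subset \mathbb C^4,$$
and $(X,o)\subset(\mathbb C^5,0)$ is defined by the $2\times2$ minors of
$$\begin{pmatrix}z_1&z_2&z_3\\ z_2&z_5&p(z_1,z_4)\end{pmatrix}.$$

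Facts 2 and 3 give the "if" part of Theorem A. **From now on, $R$ has finite CM type and $d\ge2$.** Let $M_1,\dots,M_s$ be its indecomposable MCM modules, $U$ its punctured spectrum, and $K$ a canonical divisor.

## 3. Proof of Theorem B

The first lemma is in the spirit of the decomposition theorems of [BFS].

**Lemma 3.1.** *Every big Cohen–Macaulay $R$-module $B$ has some $M_j$ as a direct summand.*

*Proof.* Put $G=\bigoplus M_j$ and $\Gamma=\operatorname{End}_R(G)$. Let $J$ be the radical of $\Gamma$, so that $J^n\subset\mathfrak m\Gamma$ for some $n$. Consider the right $\Gamma$-module $F=\operatorname{Hom}_R(G,B)$. If $F=FJ$, then $F=\mathfrak mF$. This is impossible, because $B$ is an $R$-direct summand of $F$. Hence there are $M=M_j$ and $f\colon M\to B$ with $f\notin FJ$.

Write $B=\varinjlim B_i$ as in Fact 5. For large $i$, the map $f$ lifts to compatible maps $f_i\colon M\to B_i$. Decompose $B_i$ into indecomposables. If no component of $f_i$ were an isomorphism, then $f$ would lie in $FJ$. So each $f_i$ is a split monomorphism, and $f\otimes_R N$ is injective for every $R$-module $N$.

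Take $N$ to be the Matlis dual of $M$. Since $R$ is complete, the Matlis dual of $f\otimes N$ is the map $\operatorname{Hom}(B,M)\to\operatorname{Hom}(M,M)$. This map is therefore surjective, and $f$ splits. ∎

Now let $B$ be a big Cohen–Macaulay algebra. Choose a nonzero MCM module $M$ and maps $f\colon M\to B$, $g\colon B\to M$ with $gf=1$. Since $R$ is normal, the trace of an endomorphism of $M$, computed over the fraction field, lies in $R$. Define
$$\rho\colon B\to R,\qquad \rho(b)=\frac{1}{\operatorname{rk}M}\operatorname{tr}(g\circ b\circ f),$$
where $b$ acts on $B$ by multiplication. Then $\rho$ is $R$-linear and $\rho(1)=1$. This proves the first assertion of Theorem B.

Rationality follows by an argument of Ma and Schwede [MS, §3], which we recall. Let $Z=\operatorname{Proj}T$ be a resolution of singularities, where $T=R[It]$ is a Rees algebra. Let $E\subset Z$ be the closed fibre and put $\mathfrak M=\mathfrak m+T_{>0}$. There is an exact Sancho de Salas sequence
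$$H^d_{\mathfrak M}(T)_0\xrightarrow{\ \alpha\ } H^d_{\mathfrak m}(R)\longrightarrow H^d_E(Z,\mathcal O_Z),$$
where $\alpha$ is induced by $T\to R$.

The surjection $\widehat{T_{\mathfrak M}}\to R$ factors through a quotient domain of dimension $d+1$. Choose $B'\to B$ for this domain and $R$ as in Fact 4. Since $H^d_{\mathfrak M}(B')=0$, the image of $\alpha$ dies in $H^d_{\mathfrak m}(B)$. As $R\to B$ splits, $\alpha=0$. By duality, $\Gamma(Z,\omega_Z)\to\omega$ is surjective. This is Kempf's criterion for the Cohen–Macaulay ring $R$ to have rational singularities. ∎

## 4. The $\mathbb Q$-Gorenstein case

**Theorem 4.1.** *If $d\ge3$ and $K$ has finite order $n\ge2$ in $\operatorname{Cl}(R)$, then $R\cong\mathsf V$.*

If $K$ is trivial, then $R$ is Gorenstein and Fact 2 applies. So Theorem 4.1 gives Theorem A for $\mathbb Q$-Gorenstein rings.

### 4.1. The canonical cover

Let $S=\bigoplus_{i\in\mathbb Z/n}S_i$, with $S_i\cong R(iK)$, be the canonical cover of $R=S_0$. In this section "graded" means $\mathbb Z/n$-graded, and graded maps preserve degrees. We use the following standard properties.

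* $S$ is a complete normal local domain with maximal ideal $\mathfrak n=\mathfrak m\oplus\bigoplus_{i\ne0}S_i$, and $\omega_S\cong S$.
* $\operatorname{Spec}S\to\operatorname{Spec}R$ is a $\mu_n$-torsor over $U$. Hence $S/S_1S$ has finite length, and every graded reflexive $S$-module $E$ satisfies $E\cong(S\otimes_RE_0)^{**}$.
* $\operatorname{Hom}_R(S,R)$ is freely generated over $S$ by the projection $p_0\colon S\to S_0$.

A canonical cover need not be Cohen–Macaulay in general. This is where we use Theorem B.

**Lemma 4.2.** *The ring $S$ is regular or a simple hypersurface singularity.*

*Proof.* Let $B$ be a big Cohen–Macaulay $S$-algebra. It is also one over $R$, so there is an $R$-linear map $\rho\colon B\to R$ with $\rho(1)=1$. The map
$$B\to\operatorname{Hom}_R(S,R)=Sp_0,\qquad b\mapsto(x\mapsto\rho(xb))$$
is $S$-linear. It sends $1$ to $cp_0$ for some $c$ with $p_0(c)=1$, so $c$ is a unit. Thus $S$ is a direct summand of $B$ and is Cohen–Macaulay. Since $\omega_S\cong S$, it is Gorenstein.

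Let $N$ be an MCM $S$-module. The multiplication map $S\otimes_RN\to N$ splits over the punctured spectrum, where $S$ is étale over $R$. Hence $N$ is a summand of $(S\otimes_RN)^{**}$. As an $R$-module, $N$ is a sum of copies of the $M_j$. By Krull–Schmidt, every indecomposable MCM $S$-module is therefore a summand of one of the modules $(S\otimes_RM_j)^{**}$. So $S$ has finite CM type, and Fact 2 applies. ∎

If $S$ is regular, we linearize the $\mu_n$-action. It is free outside the origin, so Fact 3 gives $R\cong\mathsf V$. **We assume for the rest of §4 that $S$ is singular**, and derive a contradiction.

### 4.2. A finiteness lemma

**Lemma 4.3.** *Fix a graded MCM $S$-module $N$ and an integer $\ell$. The graded submodules $A\subset N$ with $A_0=N_0$ and $\operatorname{length}(N/A)\le\ell$ form finitely many orbits under the graded automorphisms of $N$.*

*Proof.* These submodules need a bounded number of generators. So there is one finitely generated graded free module $F$ with exact sequences
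$$0\to E_A\to F\to A\to0$$
for all $A$. Each $E_A$ is reflexive. The degree zero part $0\to(E_A)_0\to F_0\to N_0\to0$ shows that $(E_A)_0$ is an MCM $R$-module whose rank is independent of $A$. There are finitely many such modules, and hence finitely many $E_A$ up to graded isomorphism.

Suppose $E_A\cong E_{A'}$. Since $S$ is Gorenstein of dimension at least $3$, we have $\operatorname{Ext}^1_S(N,S)=0=\operatorname{Ext}^2_S(N/A,S)$. Therefore $\operatorname{Ext}^1_S(A,S)=0$, and likewise for $A'$. The pushout of $F\leftarrow E_A\cong E_{A'}\to F$ is then isomorphic to both $F\oplus A$ and $F\oplus A'$. By Krull–Schmidt, $A\cong A'$ as graded modules. Taking double duals gives a graded automorphism of $N$ carrying $A$ to $A'$. ∎

### 4.3. Reduction to $n=2$

Choose homogeneous minimal generators $x_0,\dots,x_d$ of $\mathfrak n$, of degrees $w_0,\dots,w_d$. Put
$$\mathcal I=\{(i,j): 0\le i\le d,\ j\in\mathbb Z/n,\ j\ne0,\ j+w_i\ne0\}.$$
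Then $|\mathcal I|\ge(d+1)(n-2)\ge4(n-2)$.

For $c\in(\mathbb C^\times)^{\mathcal I}$ we define a graded $S/\mathfrak n^2$-module $H_c$. It has a basis vector $e_j$ of degree $j$ for each $j\ne0$, and a basis vector $e'_l$ of degree $l$ for each $l\in\{j+w_i:(i,j)\in\mathcal I\}$. The action is
$$x_ie_j=c_{ij}\,e'_{j+w_i}\qquad\text{for }(i,j)\in\mathcal I,$$
and all other products of an $x_i$ with a basis vector are zero.

Each $H_c$ has length at most $2(n-1)$, vanishes in degree $0$, and is a quotient of $\bigoplus_{j\ne0}S(-j)$. By Lemma 4.3, the $H_c$ fall into finitely many graded isomorphism classes.

A graded isomorphism $H_c\to H_{c'}$ induces diagonal maps on $H/\mathfrak nH$ and on $\mathfrak nH$. Thus $c'_{ij}=b_{j+w_i}c_{ij}a_j^{-1}$ for nonzero scalars $a_j,b_l$. Rescaling all these scalars simultaneously has no effect. So each isomorphism class is contained in a torus orbit of dimension at most $2(n-1)-1$. It follows that $4(n-2)\le2n-3$, and hence $n=2$.

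### 4.4. The case $n=2$

Write $S=\mathbb C[[x_0,\dots,x_d]]/(f)$, where $f$ and each variable is even or odd.

*Step 1: a normal form.* Since $S/S_1S$ has finite length, at most one variable is even. So at least three are odd. If there is an even variable, then $f$ contains a power of it, and $f$ is even. If there is none, then $f$ is even because its quadratic part $f_2$ is nonzero.

Thus $f_2=q+q'$, where $q$ involves only odd variables and $q'$ only the even variable, if there is one. For a simple singularity, $f_2$ has corank at most $2$. Moreover, if the corank is $2$, then the cubic part of $f$ is nonzero on $\ker f_2$.

Suppose $\operatorname{rk}q\le1$. Then the kernel of $q$ in the odd subspace has dimension at least $2$, so it equals $\ker f_2$. But the even series $f$ has no cubic terms in the odd variables alone. This is a contradiction, so $\operatorname{rk}q\ge2$.

The splitting lemma, carried out with homogeneous substitutions, now gives
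$$f=uv+g(y_1,\dots,y_{d-1}).$$
Here $u,v$ are odd, the $y_i$ are homogeneous and at least one is odd, and $g\in(y)^2$ is even. Also $g\ne0$, since $S$ is a domain.

*Step 2: a matrix factorization.* Write $g=\sum y_ia_i$, with $a_i\in(y)$ of the same parity as $y_i$. Take the exterior algebra over $\mathbb C[[y]]$ on symbols $e_i$, giving $e_i$ the parity of $y_i$. Let $\iota_i$ be the contraction dual to $e_i$. The operator $\sum_i(y_i\iota_i+a_ie_i\wedge)$ defines a graded matrix factorization of $g$ whose entries generate the ideal $(y)$.

This ideal is not generated by even elements. Hence some indecomposable graded summand
$$\varphi\colon Q\to P,\qquad\psi\colon P\to Q$$
has a nonzero odd entry. After interchanging $\varphi$ and $\psi$ and shifting degrees if necessary, $P$ has an odd basis vector and $Q$ has an even one.

Extend scalars to $\mathbb C[[u,v,y]]$ and form Knörrer's matrix
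$$\Phi=\begin{pmatrix}u&\varphi\\ \psi&-v\end{pmatrix}\colon P(1)\oplus Q\longrightarrow P\oplus Q(1).$$
Since $\Phi\begin{pmatrix}v&\varphi\\ \psi&-u\end{pmatrix}=f$, the module $N=\operatorname{coker}\Phi$ is a graded MCM $S$-module. We have $N/\mathfrak nN=\bar P\oplus\bar Q(1)$, where bars denote reduction modulo the maximal ideal. Both summands have nonzero odd parts.

*Step 3: automorphisms.* A graded automorphism of $N$ lifts to graded block matrices $\alpha,\beta$ with $\alpha\Phi=\Phi\beta$. Comparing the coefficients of the linear monomials $u$ and $v$ gives
$$\alpha(0)=\beta(0)=\begin{pmatrix}a&0\\0&b\end{pmatrix}.$$
Setting $u=v=0$ gives $\alpha_{11}\varphi=\varphi\beta_{22}$. So $(a,b)$ is the reduction of a graded endomorphism of $(\varphi,\psi)$. The ring of these endomorphisms is local, with residue field $\mathbb C$. Therefore $a$ and $b$ have one and the same eigenvalue $c\ne0$, and no other.

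*Step 4: infinitely many orbits.* Choose nonzero linear forms $\lambda$ on $\bar P$ and $\mu$ on $\bar Q(1)$ that vanish on the even parts. For $t\in\mathbb C^\times$, let $A_t\subset N$ be the kernel of $(\lambda,t\mu)\colon N\to\mathbb C$. It is graded, has colength one, and contains $N_0$.

Suppose a graded automorphism carries $A_t$ to $A_{t'}$. Then $(\lambda a,\,t'\mu b)=\kappa(\lambda,t\mu)$ for some scalar $\kappa$. So $\kappa$ is an eigenvalue of $a$ and $\kappa t/t'$ is an eigenvalue of $b$. By Step 3, $t=t'$.

The $A_t$ therefore lie in infinitely many orbits. This contradicts Lemma 4.3 and proves Theorem 4.1. ∎

## 5. Even dimensions

**Proposition 5.1.** *If $d$ is even, then $R$ is $\mathbb Q$-Gorenstein.*

*Proof.* Let $c_1(M)\in\operatorname{Cl}(R)$ be the determinant class. It is additive on exact sequences. For reflexive modules it satisfies
$$c_1(M^*)=-c_1(M),\qquad c_1(\operatorname{Hom}(N,\omega))=(\operatorname{rk}N)K-c_1(N).$$
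By Fact 1, every nonfree indecomposable MCM module $M$ satisfies
$$c_1(\tau M)=(\operatorname{rk}\tau M)\,K+(-1)^d\,c_1(M).\tag{1}$$

Consider the sequence $\omega,\tau\omega,\tau^2\omega,\dots$. Since $\tau$ is injective and $\omega$ is not in its image, no term repeats. By finite CM type the sequence stops, so $\tau^m\omega\cong R$ for some $m\ge0$. For even $d$, formula (1) gives
$$0=c_1(\tau^m\omega)=\Big(\sum_{i=0}^m\operatorname{rk}\tau^i\omega\Big)K.$$
The coefficient is positive, so $K$ is torsion. ∎

Together with §4, this proves Theorem A for even $d$. For odd $d$ the same computation gives the alternating sum of the ranks, which can vanish, as it does for $\mathsf W$.

## 6. Dimension three

By §4, it remains to prove the following.

**Theorem 6.1.** *If $d=3$ and $K$ has infinite order in $\operatorname{Cl}(R)$, then $R\cong\mathsf W$.*

### 6.1. Finite generation

**Lemma 6.2.** *The $R$-algebra $\bigoplus_{m\ge0}R(-mK)$ is finitely generated.*

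*Proof.* Let $L$ be the fraction field of $R$, and put $r_j=\operatorname{rk}M_j$. Fix identifications $(\bigwedge^{r_j}M_j^*)\otimes L\cong L$. Let $I_j\subset L$ be the image of $\bigwedge^{r_j}M_j^*$, and write $I_j^{**}=R(D_j)$. For $a\in\mathbb N^s$ put $I^a=\prod I_j^{a_j}$ and $D_a=\sum a_jD_j$.

We claim that every effective Weil divisor $D$ has the form
$$D=D_a+\operatorname{div}h\qquad\text{with }a\in\mathbb N^s,\ 0\ne h\in I^a.\tag{2}$$
By multiplicativity we may assume that $D=V(\mathfrak p)$ is prime. The normalization $H$ of $R/\mathfrak p$ is a finite $R$-module of depth $2$. Hence there is an exact sequence
$$0\to M\xrightarrow{\ \theta\ }R^b\to H\to0$$
with $M$ an MCM module of rank $b$, say $M=\bigoplus M_j^{a_j}$. The wedge product of the components of $\theta$ is an element $h\in I^a$. At a height one prime $\mathfrak q$, the coefficient of $D_a+\operatorname{div}h$ is the valuation of $\det\theta_{\mathfrak q}$, which is the length of $H_{\mathfrak q}$. This length is $1$ for $\mathfrak q=\mathfrak p$ and $0$ otherwise. This proves (2).

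By Gordan's lemma, the monoid
$$\Sigma=\{(a,m)\in\mathbb N^s\times\mathbb N: D_a+mK\text{ is principal}\}$$
is finitely generated. For each generator $\sigma=(a,m)$, choose $g_\sigma\in L$ with $\operatorname{div}g_\sigma=D_a+mK$. Then $g_\sigma I^a\subset R(-mK)$. We show that these finitely many finite $R$-modules generate the algebra.

Let $0\ne f\in R(-mK)$. By (2), we can write $\operatorname{div}f-mK=D_a+\operatorname{div}h$ with $h\in I^a$. Then $(a,m)\in\Sigma$, so it is a sum of generators $\sigma_i=(a^{(i)},m_i)$. The elements $f$ and $h\prod g_{\sigma_i}$ have the same divisor, and so differ by a unit of $R$. Hence $f\in\prod_i\big(g_{\sigma_i}I^{a^{(i)}}\big)$. ∎

By Artin's algebraization theorem [Ar, Theorem 3.8], we have $R\cong\widehat{\mathcal O}_{X_0,o}$ for a normal affine threefold $X_0$ that is smooth outside $o$. By Lemma 6.2 and faithful flatness, $\bigoplus_m\mathcal O_{X_0}(-mK_{X_0})$ is finitely generated. Let $Y_0$ be its relative Proj.

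By [KM2, Lemma 6.2], $Y_0$ is normal, the morphism $Y_0\to X_0$ is small, and $-K_{Y_0}$ is $\mathbb Q$-Cartier and relatively ample. The morphism is an isomorphism outside $o$. It is not an isomorphism at $o$, since $K$ has infinite order. So its fibre $C$ over $o$ is a curve.

Put $Y=Y_0\times_{X_0}\operatorname{Spec}R$. This scheme is normal, $Y\setminus C=U$, and $Y$ has the same completed local rings along $C$ as $Y_0$.

### 6.2. Finite CM type passes to $Y$

The next argument adapts to threefolds the full sheaves used for surfaces in [Es].

**Lemma 6.3.** *For every closed point $y\in C$, the ring $\widehat{\mathcal O}_{Y,y}$ is Cohen–Macaulay of finite CM type.*

*Proof.* Since $C$ has codimension two, reflexive sheaves $\mathcal F$ on $Y$ correspond to reflexive $R$-modules, via $M=\Gamma(Y,\mathcal F)=\Gamma(U,\mathcal F)$. Let $\mathcal M_j$ correspond to $M_j$.

For such an $\mathcal F$ we have $H^1_C(Y,\mathcal F)=0$. We also have $H^2(Y,\mathcal F)=0$, because the fibres have dimension at most one. As $H^1(U,\mathcal F)=H^2_{\mathfrak m}(M)$, we obtain an exact sequence
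$$0\to H^1(Y,\mathcal F)\to H^2_{\mathfrak m}(M)\to H^2_C(Y,\mathcal F)\to0.\tag{3}$$

Taking $\mathcal F=\mathcal O_Y$ gives $H^2_C(Y,\mathcal O_Y)=0$. The group $H^2_y(\mathcal O_Y)$ embeds in this one, because $H^1_{C\setminus y}(Y\setminus y,\mathcal O_Y)=0$ by normality. So $Y$ is Cohen–Macaulay.

By Grothendieck duality and local duality, $H^2_C(Y,\mathcal F)$ is Matlis dual to $\operatorname{Ext}^1_Y(\mathcal F,\omega_Y)$. Hence (3) gives
$$M\text{ is MCM}\iff H^1(Y,\mathcal F)=0=\operatorname{Ext}^1_Y(\mathcal F,\omega_Y).\tag{4}$$
In particular, both vanishings hold for $\mathcal O_Y$ and for $\omega_Y$, which correspond to $R$ and $\omega$.

Let $N$ be an MCM $\mathcal O_{Y,y}$-module. Extend it to a reflexive sheaf $\mathcal F_0$ on $Y$. Generators of the finite $R$-module $H^1(Y,\mathcal F_0)$ define an extension
$$0\to\mathcal F_0\to\mathcal F_1\to\mathcal O_Y^a\to0$$
with $H^1(Y,\mathcal F_1)=0$. Generators of $\operatorname{Ext}^1_Y(\mathcal F_1,\omega_Y)$ then define an extension
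$$0\to\omega_Y^b\to\mathcal F_2\to\mathcal F_1\to0$$
with $\operatorname{Ext}^1_Y(\mathcal F_2,\omega_Y)=0$. We also have $H^1(Y,\mathcal F_2)=0$, and $\mathcal F_2$ is reflexive. By (4), $\mathcal F_2$ is a direct sum of copies of the $\mathcal M_j$.

The first extension splits at $y$. So $\mathcal F_{1,y}$ is MCM, and the second extension also splits at $y$. Thus $N$ is a summand of a direct sum of copies of the fixed module $\bigoplus_j\mathcal M_{j,y}$. Fact 6 completes the proof. ∎

### 6.3. Proof of Theorem 6.1

Each ring $\widehat{\mathcal O}_{Y,y}$ in Lemma 6.3 is three-dimensional, $\mathbb Q$-Gorenstein and of finite CM type. By §4 it is regular, a simple hypersurface singularity, or isomorphic to $\mathsf V$.

Simple threefold singularities are isolated compound Du Val points, so they are terminal of index one. The singularity $\mathsf V=\frac12(1,1,1)$ is terminal of index two. Therefore $Y_0\to X_0$ is a flipping contraction to which Fact 7 applies.

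Its non-Gorenstein point must be $\mathsf V$, whose index-one cover is smooth. So the series $x_1x_2+p(x_3^2,x_4)$ has a linear term, which means $\partial p/\partial x_4(0,0)\ne0$. Hence $z_1,z_2,z_5,z_3,p(z_1,z_4)$ are coordinates on $(\mathbb C^5,0)$. Renaming them $x_0,x_1,x_2,y_0,y_1$ turns the matrix of Fact 7 into the matrix defining $\mathsf W$. Thus $R\cong\mathsf W$.

This proves Theorem 6.1 and completes the proof of Theorem A. ∎
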